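\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage[leqno]{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}

\title{On the exponent in the effective Matsusaka theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we study how large $m$ has to be for $mL$ to be very ample, when $L$ is an ample divisor on a smooth complex projective variety $X$ of fixed dimension $n$. The theorems of Siu and Demailly bound $m$ by a polynomial in $L^n$ and $K_X\cdot L^{n-1}$, whose degree can be taken of order $2^n$. We show that this exponential growth cannot be avoided: for $n$ large, every such polynomial has degree at least $2^{n/1200}$, whatever its coefficients are. This remains true if one only asks $mL$ to be base--point--free, or $mL-K_X$ to be nef, and if $K_X$ is ample. The examples are double covers of fiber products of rational surfaces.
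\end{abstract}

\maketitle

\section*{Introduction}

Let $L$ be an ample divisor on a smooth complex projective variety $X$ of dimension $n$. Matsusaka's big theorem (see~\cite{Mat}) says that $mL$ is very ample as soon as $m$ exceeds a number depending only on the Hilbert polynomial of $L$. It is the basic boundedness result behind the construction of moduli of polarized varieties. Koll\'ar and Matsusaka showed in~\cite{KM} that this number can be chosen to depend only on $n$, $L^n$ and $K_X\cdot L^{n-1}$.

\medskip

Siu made the theorem effective in~\cite{Siu93}. For fixed $n$ his bound is polynomial in $L^n$ and $K_X\cdot L^{n-1}$, with exponents of order $4^n$. Demailly lowered this order to $3^n$ (see~\cite{Dem}), and Siu lowered it again to $2^n$ (see~\cite{Siu02}). To compare such results, let $e(n)$ be the infimum of the numbers $e\geq 0$ for which there is a constant $C=C(n,e)$ such that
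\[
mL \text{ is very ample for all } \ m\geq C\,\bigl(L^n+|K_X\cdot L^{n-1}|\bigr)^{e}
\]
and all $(X,L)$ of dimension $n$. Thus $e(n)=O(2^n)$. For surfaces, Fern\'andez del Busto proved a quadratic bound in~\cite{FdB}, where he also reproduces an example of Xiao for which $m$ grows linearly with $L^2+|K_X\cdot L|$. We know of no example in the literature that forces $e(n)$ to grow with $n$.

\medskip

In the known proofs the exponent is multiplied by a fixed factor each time the dimension of a base locus is lowered. It is natural to ask whether this loss is due to the method, all the more since freeness of adjoint bundles, which is also proved by cutting down base loci, admits bounds polynomial in $n$ (see~\cite{AS} and~\cite{Han}). We prove that the loss is real:

\begin{theorem}\label{main}
There is an absolute constant $h_0$ with the following property. Let $n>480$, let $r=\lfloor (n-1)/480\rfloor$ and let $h\geq\max(h_0,5n)$ be an integer. Then there is a smooth projective variety $X$ of dimension $n$, with $K_X$ ample, and an ample divisor $L$ on $X$ such that
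\begin{enumerate}
\item[1)] $L^n\leq h^{18n}$ and $K_X\cdot L^{n-1}\leq h^{18n}$;
\item[2)] $|mL|$ has base points for every positive integer $m<h^{(4/3)^r/n-18}$;
\item[3)] $mL-K_X$ is not nef for any of these values of $m$.
\end{enumerate}
\end{theorem}

Letting $h$ tend to infinity with $n$ fixed gives $e(n)\geq 2^{n/1200}$ for all large $n$ (see Corollary~\ref{exponent}). Together with Siu's theorem, this shows that $\log e(n)$ has exact order $n$. In particular there is no effective Matsusaka theorem with exponents polynomial in $n$, however large the dimensional constant is allowed to be.

\medskip

Section~\ref{surfaces} deals with blow--ups of $\PP^2$ at $13$ points which carry two elliptic pencils. For each Farey interval we find such a surface with a curve that cuts a prescribed facet of the nef cone. We use here a phenomenon exploited by Lesieutre in~\cite{Les}: in a family of blow--ups of the plane, infinitely many $(-2)$--classes become effective, each on its own divisor. We control the nef cone by specializing to points on a cubic, in the manner of Looijenga and Harbourne (see~\cite{Loo} and~\cite{Har}).

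\medskip

In Section~\ref{products} we join many of these surfaces in a chain by taking fiber products over $\PP^1$, as Schoen did in~\cite{Sch} with two rational elliptic surfaces. Along the chain, nef thresholds are transformed by explicit fractional linear maps, one for each Farey interval. The problem then becomes arithmetic: starting from two rational numbers of small height, we have to bring them very close to each other using few of these maps.

\medskip

Section~\ref{chains} solves this arithmetic problem. We aim from both sides at a real number with very large partial quotients. Such a number lies in many Farey intervals, and van der Corput's method shows that this gives enough choices to raise the error to the power $4/3$ with a bounded number of maps. In Section~\ref{conclusion} we prove Theorem~\ref{main} and draw its consequences.

\section{Preliminaries and notation}

We collect here our conventions, two elementary lemmas and the two results from the literature that the proofs depend on.

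\medskip

\noindent{\bf Convention.} We work over $\mathbf C$. Curves are reduced and irreducible. The constants implied by $O(\cdot)$, $\ll$ and $\asymp$ are absolute unless we say otherwise. For $\QQ$--divisors we write $D\leq D'$ if $D'-D$ is $\QQ$--linearly equivalent to an effective $\QQ$--divisor.

\begin{lemma}\label{norm}
Let $X$ be a smooth projective variety of dimension $n$, let $L$ be ample, let $H$ be nef and let $\Gamma\subset X$ be a curve. If $|mL|$ is base--point--free, $m\geq1$, then
\[
H\cdot\Gamma\leq m^n\,(L\cdot\Gamma)\,(L^{n-1}\cdot H).
\]
\end{lemma}

\begin{proof}
A general choice of $n+1$ sections of $mL$ gives a finite morphism $\phi:X\to\PP^n$, which is flat because $X$ is smooth. The cycle $\phi^*\phi_*\Gamma-\Gamma$ is effective, and $\phi_*\Gamma$ is rationally equivalent to $m(L\cdot\Gamma)$ times a line. Hence $H\cdot\Gamma\leq H\cdot\phi^*\phi_*\Gamma=m(L\cdot\Gamma)\,(mL)^{n-1}\cdot H$.
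\end{proof}

\begin{lemma}\label{compare}
If $L$ and $H$ are nef divisors on a projective variety of dimension $n$ and $L\leq aH$ with $a>0$, then $L^i\cdot H^{n-i}\leq a^iH^n$ for $0\leq i\leq n$.
\end{lemma}

\begin{proof}
We have $(aH-L)\cdot L^{i-1}\cdot H^{n-i}\geq0$ for $1\leq i\leq n$.
\end{proof}

\begin{nota}\label{blowups}
Let $U\subset(\PP^2)^{13}$ be the set of $13$--tuples $\mathbf x=(x_1,\dots,x_{13})$ of distinct points.
\begin{enumerate}
\item[(1)] We denote by $S_{\mathbf x}$ the blow--up of $\PP^2$ at $\mathbf x$, by $E_0$ the pullback of a line and by $E_1,\dots,E_{13}$ the exceptional curves. This basis identifies the Picard groups of all the $S_{\mathbf x}$. The canonical class is $K=-3E_0+E_1+\dots+E_{13}$, and $K^2=-4$.
\item[(2)] We denote by $W$ the group of isometries generated by the permutations of $E_1,\dots,E_{13}$ and by the reflection in $E_0-E_1-E_2-E_3$.
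\end{enumerate}
\end{nota}

If $D\cdot E_0\geq0$, then $h^2(D)=0$ by Serre duality. Thus Riemann--Roch gives the following on every $S_{\mathbf x}$:
\begin{equation}\label{RR}
\text{if } D\cdot E_0\geq 0 \text{ and } D^2\geq K\cdot D, \text{ then } D \text{ is effective}.
\end{equation}

\begin{theorem}[{Nagata; see~\cite{Nag} and~\cite[Chapter VI]{DO}}]\label{cremona}
For very general $\mathbf x$, the group $W$ preserves the set of effective classes, and hence the nef cone, of $S_{\mathbf x}$.
\end{theorem}

\begin{theorem}[{van der Corput; see~\cite[Theorem 2.9]{GK}, with $q=4$}]\label{vdC}
Let $f$ be a real function with six continuous derivatives on an interval $J\subset(N,2N]$. Suppose that $|f^{(i)}|\asymp \Theta N^{-i}$ on $J$ for $1\leq i\leq 6$. Then
\[
\sum_{l\in J\cap\ZZ}e^{2\pi i f(l)}\ll \Theta^{1/62}N^{1-6/62}+N/\Theta,
\]
where the implied constant depends only on those in the hypothesis.
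\end{theorem}

\section{Rational surfaces with two elliptic pencils}\label{surfaces}

In this section we construct the surfaces out of which $X$ will be built. Everything takes place in a sublattice of rank $3$ of the Picard group, which we describe first.

\begin{nota}
We set
\[
F=3E_0-\sum_{i=1}^9E_i,\qquad G=3E_0-\sum_{i=1}^5E_i-\sum_{i=10}^{13}E_i,\qquad \Lambda=E_1-E_2 .
\]
These classes are orthogonal to $K$, and
\[
F^2=G^2=F\cdot\Lambda=G\cdot\Lambda=0,\qquad F\cdot G=4,\qquad \Lambda^2=-2 .
\]
We identify the lattice that they span with $\mathrm{Sym}^2\ZZ^2$ by means of $F=e_1^2$, $G=e_2^2$ and $\Lambda=e_1e_2$. The self--intersection is then $-2$ times the discriminant, so $\mathrm{GL}_2(\ZZ)$ acts by isometries. For $u=(a,b)\in\ZZ^2$ we write
\[
F_u=u^2=a^2F+b^2G+2ab\Lambda,\qquad\text{and we set}\qquad B=F_{(1,1)}=F+G+2\Lambda .
\]
Every $F_u$ is effective by~\eqref{RR}.

For the rest of this section, $v=(a,b)$ and $w=(c,d)$ have positive integer entries and $ad-bc=\pm1$. We put
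\[
t=ad+bc,\qquad R=vw=acF+bdG+t\Lambda .
\]
Note that $t\geq3$ and $t^2=1+4abcd$. The classes $F_v,F_w,R$ form another basis of our lattice, with the same intersection numbers as $F,G,\Lambda$. Moreover
\begin{equation}\label{change}
\begin{gathered}
F=d^2F_v+b^2F_w-2bdR,\qquad G=c^2F_v+a^2F_w-2acR,\\
acF-bdG=\pm(cdF_v-abF_w).
\end{gathered}
\end{equation}
\end{nota}

\begin{lemma}\label{minusone}
If $u\in\ZZ^2$ is primitive and $E$ is a $(-1)$--curve on any $S_{\mathbf x}$, then $F_u\cdot E\geq0$.
\end{lemma}

\begin{proof}
We claim that $F_u$ lies in the $W$--orbit of $F$. We write classes by their degree and nonzero multiplicities, up to order. Reflecting each time with respect to the three largest multiplicities, we get
\[
(3;2,1^7)\to(2;1^6)\to(1;1^3),\qquad (6;4,2^3,1^8)\to(4;2^2,1^8)\to(3;1^9).
\]
The classes $F+\Lambda$ and $G+\Lambda$ are of type $(3;2,1^7)$, so the reflections in them belong to $W$. So does the reflection in $\Lambda$. The class $B$ is of type $(6;4,2^3,1^8)$, so $G$ and $B$ lie in the orbit of $F$.

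The reflections in $\Lambda$, $F+\Lambda$ and $G+\Lambda$ act on the classes $F_u$ by sending $u=(u_1,u_2)$ to $(-u_1,u_2)$, $(2u_2-u_1,u_2)$ and $(u_1,2u_1-u_2)$ respectively. Also $F_{-u}=F_u$. Thus we may assume $u_1,u_2\geq0$, and we can lower $u_1+u_2$ until $u$ is $(1,0)$, $(0,1)$ or $(1,1)$. This proves the claim.

On a very general blow--up, $F$ is the class of a curve of self--intersection $0$, so it is nef. Then $F_u$ is nef there by Theorem~\ref{cremona}. The class of $E$ is effective there by~\eqref{RR}, and the lemma follows.
\end{proof}

We start with a surface that has all the properties we need except the ampleness of $F+G$.

\begin{lemma}\label{special}
There is a point $\mathbf o\in U$ whose $13$ entries lie on a smooth cubic $D$ and such that, on $S_{\mathbf o}$,
\begin{enumerate}
\item[1)] $|F|$ and $|G|$ are base--point--free pencils, and the strict transform of $D$ is the only curve orthogonal to both $F$ and $G$;
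\item[2)] $R$ is effective;
\item[3)] $F_v$ and $F_w$ are nef.
\end{enumerate}
\end{lemma}

\begin{proof}
Give a smooth cubic $D$ the group law with origin at a flex. Choose ten $\ZZ$--linearly independent points $x_2,\dots,x_8,x_{10},x_{11},x_{12}\in D$. Define $x_1$, $x_9$ and $x_{13}$ by requiring that $x_1-x_2$ have exact order $t$ and that
\[
x_1+\dots+x_9=0,\qquad x_1+\dots+x_5+x_{10}+\dots+x_{13}=0 .
\]
Consider the homomorphism $K^\perp\to D$ that sends $m_0E_0-\sum m_iE_i$ to $\sum m_ix_i$. Its kernel is
\begin{equation}\label{kernel}
\ZZ F+\ZZ G+\ZZ\,t\Lambda .
\end{equation}
Indeed, after subtracting multiples of $F$ and $G$ from an element of the kernel we may assume $m_9=m_{13}=0$. Linear independence then gives $m_1+m_2=0$ and $m_i=0$ for $i\geq3$, and it follows that $t$ divides $m_1$ and $m_0=0$. No class $E_i-E_j$ with $i\ne j$ lies in~\eqref{kernel}, so the points are distinct. They define $\mathbf o$.

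We also denote by $D\in|-K|$ the strict transform of the cubic. Then~\eqref{kernel} is the group of classes whose restriction to $D$ is trivial. By adjunction, a curve of negative self--intersection other than $D$ is either a $(-1)$--curve or a $(-2)$--curve disjoint from $D$. The class of the latter lies in~\eqref{kernel}.

\smallskip

\noindent\emph{Step 1.} We prove 1). On the blow--up of $x_1,\dots,x_9$ the cubic has trivial normal bundle. Since this surface is regular, the cubic moves in a complete base--point--free pencil. The same argument applies to $G$.

Now let $\Gamma\neq D$ be a curve with $F\cdot\Gamma=G\cdot\Gamma=0$. Then $\Gamma^2<0$ by the Hodge index theorem. If $\Gamma$ is a $(-1)$--curve, then $D\cdot\Gamma=1$, and $F=D+E_{10}+\dots+E_{13}$ forces $\Gamma=E_i$ with $i\geq10$. This contradicts $G\cdot\Gamma=0$. If $\Gamma$ is a $(-2)$--curve, then its class is $\pm\Lambda$, which does not lie in~\eqref{kernel}.

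\smallskip

\noindent\emph{Step 2.} We prove 2). The restriction of $R$ to $D$ is trivial and $h^2(R-D)=h^0(-R)=0$. Thus $H^1(R)$ surjects onto $H^1(\mathcal O_D)\neq0$. Since $\chi(R)=0$ and $h^2(R)=0$, we get $h^0(R)>0$.

\smallskip

\noindent\emph{Step 3.} We prove 3). Suppose that a curve $\Gamma$ has negative intersection with $F_v$ or with $F_w$. These classes are effective and orthogonal to $D$, so $\Gamma^2<0$ and $\Gamma\neq D$. By Lemma~\ref{minusone}, $\Gamma$ is a $(-2)$--curve. Write
\[
\Gamma=\alpha F_v+\beta F_w+\gamma R=\alpha'F+\beta'G+\gamma'\Lambda
\]
with integer coefficients. Then $\gamma^2=1+4\alpha\beta$, $\gamma'^2=1+4\alpha'\beta'$ and $t$ divides $\gamma'$.

In particular $\alpha\beta\geq0$. As $F_v\cdot\Gamma=4\beta$ and $F_w\cdot\Gamma=4\alpha$, both $\alpha$ and $\beta$ are nonpositive, and one of them is negative. From $0\leq F\cdot\Gamma=4(\alpha b^2+\beta d^2+\gamma bd)$ we get $\gamma>0$, so $R\cdot\Gamma=-2\gamma<0$. By 2), $R-\Gamma$ is effective.

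Intersecting $\Gamma$ and $R-\Gamma$ with the nef classes $G$ and $F$ gives $0\leq\alpha'\leq ac$ and $0\leq\beta'\leq bd$. Hence $0<\gamma'^2\leq t^2$. Since $t$ divides $\gamma'$, equality holds, so $\Gamma=R$ or $\Gamma=R-2t\Lambda$. Both classes have nonnegative intersection with $F_v$ and $F_w$, which is a contradiction.
\end{proof}

Now we move the points off the cubic, keeping the two pencils and the class $R$.

\begin{prop}\label{surface}
There is a surface $S=S_{\mathbf x}$ on which
\begin{enumerate}
\item[1)] $|F|$ and $|G|$ are base--point--free pencils and $F+G$ is ample;
\item[2)] $F_v$ and $F_w$ are nef;
\item[3)] there is a curve $C$ with $F_v\cdot C=F_w\cdot C=0$, $F\cdot C>0$ and $G\cdot C>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z\subset U$ be the closed set where $h^0(F)\geq2$, $h^0(G)\geq2$ and $h^0(R)\geq1$. Each of the first two conditions says locally that a $9\times10$ matrix has rank at most $8$, which is a condition of codimension at most $2$. Since $\chi(R)=0$ and $h^2(R)=0$ on all of $U$, the cohomology of $R$ is computed locally by a square matrix, and the third condition is the vanishing of its determinant. As $U$ is smooth of dimension $26$, every component of $Z$ has dimension at least $21$. Let $T$ be a component through $\mathbf o$.

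We claim that $-K$ is not effective at a general point of $T$. The curve $D$ is the only cubic through $\mathbf o$, so any cubic through a configuration close to $\mathbf o$ is smooth. If this configuration lies in $Z$, then $x_9$ and $x_{13}$ are determined by the cubic and the other eleven points, because of the two pencils. Such configurations therefore depend on at most $9+11=20$ parameters, and the claim follows.

Let $\mathbf x$ be a very general point of $T$. By semicontinuity, every class that is effective on $S_{\mathbf x}$ is effective on $S_{\mathbf o}$. This proves 2). The functions $h^0(F)$ and $h^0(G)$ are equal to $2$ on a neighborhood of $\mathbf o$ in $T$. Hence sections extend from $S_{\mathbf o}$, and $|F|$ and $|G|$ are base--point--free pencils on $S_{\mathbf x}$.

Suppose that a curve $\Gamma\subset S_{\mathbf x}$ is orthogonal to $F+G$. Its class is effective on $S_{\mathbf o}$, so it is a positive multiple of $-K$ by Lemma~\ref{special}, 1). Since $\Gamma$ lies in a member of $|F|$, we have $E_0\cdot\Gamma\leq3$. Thus $\Gamma\in|-K|$, contrary to the claim. As $(F+G)^2=8$, the Nakai--Moishezon criterion completes the proof of 1).

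Finally, let $C$ be a component of a member of $|R|$. The nef classes $F_v$ and $F_w$ are orthogonal to $R$, hence to $C$. By~\eqref{change}, $F\cdot C=-2bd\,R\cdot C$ and $G\cdot C=-2ac\,R\cdot C$. These numbers have the same sign and their sum is positive, which proves 3).
\end{proof}

\section{Fiber products and their nef thresholds}\label{products}

In this section we reduce Theorem~\ref{main} to a statement about rational numbers.

\begin{defi}
A \emph{Farey interval} is an interval $I=[z,z']$ with $z=p/q$ and $z'=p'/q'$, where $p,q,p',q'$ are positive integers and $p'q-pq'=1$. We associate to it the map
\begin{equation}\label{Psi}
\Psi_I(y)=y+1+\frac{(y-z)(z'-y)}{y+zz'}=\frac{(z+1)(z'+1)\,y}{y+zz'} .
\end{equation}
A pair $(y,y^+)$ of rational numbers is a \emph{step} if $y^+=\Psi_I(y)$ for some Farey interval $I$ containing $y$ in its interior. A \emph{chain} is a finite sequence in which any two consecutive terms form a step.
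\end{defi}

The next lemma explains the geometric meaning of a step.

\begin{lemma}\label{step}
Let $(y,y^+)$ be a step and let
\[
M=B+\frac1y\,F-\frac1{y^+}\,G .
\]
There are a surface $S$ and a curve $C$ as in Proposition~\ref{surface} such that $M$ is nef, $M\cdot C=0$, and $M+F-\epsilon G$ and $M+G-\epsilon F$ are nef for all small $\epsilon>0$.
\end{lemma}

\begin{proof}
Let $I=[p/q,p'/q']$ be the interval of the step. Apply Proposition~\ref{surface} to $v=(p+q,p)$ and $w=(p'+q',p')$. We have
\[
\frac{F_v}{p(p+q)}=B+\frac1z\,F-\frac1{z+1}\,G,\qquad
\frac{F_w}{p'(p'+q')}=B+\frac1{z'}\,F-\frac1{z'+1}\,G .
\]
By~\eqref{Psi}, $1/\Psi_I(y)$ is an affine function of $1/y$. It takes the values $1/(z+1)$ and $1/(z'+1)$ at $y=z$ and $y=z'$. Hence $M$ is a combination of $F_v$ and $F_w$ with strictly positive coefficients, so $M$ is nef and $M\cdot C=0$. By the last relation in~\eqref{change}, $M\pm\epsilon(acF-bdG)$ is nef for small $\epsilon$. Adding a positive multiple of $F$ or of $G$ gives the remaining assertion.
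\end{proof}

\begin{prop}\label{variety}
Let $\nu\geq1$ and $n\geq2\nu+1$. Let $y_0,\dots,y_\nu$ and $y'_\nu,\dots,y'_{2\nu}$ be chains with $y_0\geq1$ and $y_\nu<y'_\nu$. Let $A\geq2$ be an integer such that $A/y_0$ and $A/y'_{2\nu}$ are integers. Then there are a smooth projective variety $X$ of dimension $n$, ample divisors $H$ and $L$ on $X$ and a curve $\Gamma\subset X$ such that
\begin{enumerate}
\item[1)] $K_X-H$ is nef;
\item[2)] $L^n$, $K_X\cdot L^{n-1}$ and $A\,(L^{n-1}\cdot H)$ are at most $(16A)^n\,n!$;
\item[3)] $L\cdot\Gamma\leq A\,(y'_\nu-y_\nu)\,H\cdot\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
For $1\leq j\leq2\nu$, let $S_j$, $C_j$ and $M_j$ be given by Lemma~\ref{step} for the step $(y_{j-1},y_j)$ if $j\leq\nu$, and for the step $(y'_{j-1},y'_j)$ if $j>\nu$. Let $f_j,g_j:S_j\to\PP^1$ be the morphisms given by $|F|$ and $|G|$. They have sections, namely $E_6$ and $E_{10}$, so their fibers are connected.

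\smallskip

\noindent\emph{Step 1. The fiber product.} Let $Y_1=S_1$, and let $Y_{j+1}=Y_j\times_{\PP^1}S_{j+1}$ be the fiber product of $f_{j+1}$ and of the map $Y_j\to\PP^1$ induced by $g_j$. We first compose $f_{j+1}$ with an automorphism of $\PP^1$, so that the finite sets of critical values of these two maps are disjoint. Then $Y_{j+1}$ is smooth and connected, of dimension $j+2$. Put
\[
Y=Y_{2\nu}\times(\PP^1)^{n-2\nu-1}.
\]
The projections $Y\to S_j$ are surjective. We denote by $B_j$, $K_j$ and again $M_j$ the pullbacks of $B$, $K$ and $M_j$ from $S_j$.

The maps $f_1$, $g_1=f_2$, \dots, $g_{2\nu}$ and the projections to the last factors define a morphism $Y\to(\PP^1)^n$. It is finite of degree $4^{2\nu}$, because each $(f_j,g_j)$ is finite of degree $4$. Let $P_0,\dots,P_{n-1}$ be the pullbacks of the classes of a point on the $n$ factors. Thus $F$ and $G$ on $S_j$ pull back to $P_{j-1}$ and $P_j$. The divisor $H_Y=\sum P_i$ is ample and base--point--free, with $H_Y^n=4^{2\nu}n!$. We put $Q=\sum_{i>2\nu}P_i$.

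\smallskip

\noindent\emph{Step 2. The polarization.} Let $\delta=1/y_\nu-1/y'_\nu$. Chains are increasing, so $y_\nu\geq1$ and $0<\delta\leq y'_\nu-y_\nu$. The sum of the $M_j$ telescopes, and we define
\begin{equation}\label{Lzero}
L_0=\sum_{j=1}^{2\nu}B_j+\frac1{y_0}P_0-\frac1{y'_{2\nu}}P_{2\nu}+Q=\sum_{j=1}^{2\nu}M_j+\delta P_\nu+Q .
\end{equation}
The first expression shows that $AL_0$ is integral. The second shows that $L_0$ and all the $L_0-M_j$ are nef.

We claim that for each $i$ there is $\alpha>0$ such that $\alpha L_0-P_i$ is nef. This is clear for $i=\nu$ and for $i>2\nu$. If it holds for $i=j-1$, where $1\leq j\leq2\nu$, then by Lemma~\ref{step}
\[
(\alpha+1)L_0-\epsilon P_j=(\alpha L_0-P_{j-1})+(L_0-M_j)+(M_j+P_{j-1}-\epsilon P_j)
\]
is nef for small $\epsilon>0$, so it holds for $i=j$. In the same way one passes from $j$ to $j-1$, and the claim follows. Thus a multiple of $L_0$ is the sum of $H_Y$ and a nef class, so $L_0$ is ample.

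Since $2(F+G)-B=F_{(1,-1)}$ is effective and $y_0\geq1$, we also have $L_0\leq4H_Y$.

\smallskip

\noindent\emph{Step 3. The curve.} Both $f_j$ and $g_j$ are finite and surjective on $C_j$. Hence $C_1\times_{\PP^1}\dots\times_{\PP^1}C_{2\nu}$ is finite and surjective over $C_1$, and it contains a curve. Taking its product with a point of $(\PP^1)^{n-2\nu-1}$, we get a curve $\Gamma_0\subset Y$ with $Q\cdot\Gamma_0=0$ and $M_j\cdot\Gamma_0=0$ for all $j$. By~\eqref{Lzero},
\begin{equation}\label{small}
L_0\cdot\Gamma_0=\delta\,P_\nu\cdot\Gamma_0\leq(y'_\nu-y_\nu)\,H_Y\cdot\Gamma_0 .
\end{equation}

\smallskip

\noindent\emph{Step 4. The double cover.} Adjunction gives
\[
K_Y=\sum_{j=1}^{2\nu}(K_j+P_{j-1}+P_j)-P_0-P_{2\nu}-2Q .
\]
On $S_j$, the class $K+F+G=F+E_6+\dots+E_9$ is nef, because $F$ is nef and $K+F+G$ is orthogonal to $E_6,\dots,E_9$. Moreover $F+G-K$ is effective by~\eqref{RR}. Therefore $K_Y+2H_Y$ is nef and $K_Y\leq4H_Y$.

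Let $\pi:X\to Y$ be the double cover branched along a smooth member of $|6H_Y|$, with $K_X=\pi^*(K_Y+3H_Y)$. Put $H=\pi^*H_Y$ and $L=\pi^*(AL_0)$, and let $\Gamma$ be a curve over $\Gamma_0$. Then 1) holds, and 3) follows from~\eqref{small}. Finally, $L\leq4AH$, $K_X\leq7H\leq4AH$ and $H^n=2\cdot4^{2\nu}n!\leq4^nn!$. So 2) follows from Lemma~\ref{compare}.
\end{proof}

\section{Chains that nearly meet}\label{chains}

In this section we find two chains whose outer ends have small height and whose inner ends are extremely close. Throughout, $s=240$. We need first to know that sums of $s$ reciprocals are finely distributed, and we prove it with the circle method.

\begin{lemma}\label{dense}
There is an absolute constant $k_0$ with the following property. Let $k\geq k_0$, $\rho\in[0,1]$, $\omega_1,\dots,\omega_s\in[\frac12,1]$ and $\tau\in[1.1s,1.4s]$ be real numbers. Then there are integers $l_1,\dots,l_s\in(k/4,k/2]$ such that
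\[
\Bigl|\,\sum_{j=1}^s\omega_j\Bigl(\frac{k}{l_j+\rho}-1\Bigr)-\tau\Bigr|\leq k^{-4.7}.
\]
\end{lemma}

\begin{proof}
Choose the $l_j$ independently and uniformly among the integers in $(k/4,k/2]$, and let $V$ be the sum in the statement. We compare it with $V'=\sum\omega_j(1/x_j-1)$, where the $x_j$ are independent and uniform in $[\frac14,\frac12]$. Let $\phi_j(\lambda)$ and $\psi_j(\lambda)$ be the expected values of $e^{2\pi i\lambda(\cdot)}$ on the $j$th summands of $V$ and of $V'$. Put $T=k^{4.75}$.

Comparing a Riemann sum with its integral gives $|\phi_j-\psi_j|\ll(1+|\lambda|)/k$, and integration by parts gives $|\psi_j|\ll1/|\lambda|$. Theorem~\ref{vdC} applies to $f(x)=\lambda\omega_jk/(x+\rho)$, with $N=k/4$ and $\Theta=|\lambda|$. It gives
\[
|\phi_j(\lambda)|\ll(|\lambda|k^{-6})^{1/62}+|\lambda|^{-1}\ll k^{-1.25/62}\qquad\text{for } k^{1/4}\leq|\lambda|\leq T .
\]
We use the first estimate for $|\lambda|\leq k^{1/4}$ and the other two in the remaining range. Since $1.25s/62=300/62>4.75$, we obtain
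\begin{equation}\label{fourier}
\int_{-T}^{T}\Bigl|\prod_j\phi_j-\prod_j\psi_j\Bigr|\,d\lambda\ll k^{-1/2}+k^{4.75-300/62},
\end{equation}
which tends to $0$ as $k\to\infty$.

Fix a Schwartz function $\Phi\geq0$ of integral $1$ whose Fourier transform is supported in $[-1,1]$, and put $\Phi_T(x)=T\Phi(Tx)$. By Fourier inversion, the expected values of $\Phi_T(V-\tau)$ and $\Phi_T(V'-\tau)$ differ by at most the integral in~\eqref{fourier}.

The $j$th summand of $V'$ has density at least $1/4$ on $[\omega_j,3\omega_j]$. The convolution of the indicator functions of these intervals depends continuously on the point and on the $\omega_j$. It is positive on $(\sum\omega_j,3\sum\omega_j)$, which contains $(s,1.5s)$. By compactness, the density of $V'$ on $[1.1s-1,1.4s+1]$ is bounded below by an absolute constant $c_0>0$. So for $k$ large, the expected value of $\Phi_T(V'-\tau)$ is at least $c_0/2$, and that of $\Phi_T(V-\tau)$ is at least $c_0/4$.

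If $|V-\tau|>k^{-4.7}$ for every choice of the $l_j$, then $\Phi_T(V-\tau)\ll T\,(k^{0.05})^{-100}=k^{-1/4}$ for every choice. This is a contradiction for $k$ large.
\end{proof}

\begin{prop}\label{meet}
There is an absolute constant $h_0\geq64$ with the following property. Let $r\geq1$ and $\nu=rs$, and let $h\geq\max(h_0,5(2\nu+1))$ be an integer. Then there are chains $y_0,\dots,y_\nu$ and $y'_\nu,\dots,y'_{2\nu}$ such that $y_0$ and $y'_{2\nu}$ belong to $h^{-7}\ZZ\cap[1,2h]$ and
\[
0<y'_\nu-y_\nu\leq h^{-(4/3)^r}.
\]
\end{prop}

\begin{proof}
We will require $h$ to exceed some absolute constants as we go along.

\smallskip

\noindent\emph{Step 1. The target.} Let $\xi=[0;a_1,a_2,\dots]$ be the continued fraction, with convergents $p_i/q_i$, defined by $a_1=h$ and $a_{i+1}=\lceil q_i^{1/3}\rceil$ for $i\geq1$. Thus $q_1=h$ and $q_i^{4/3}\leq q_{i+1}\ll q_i^{4/3}$. For $i\geq1$ put
\[
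\rho_i=\frac{q_{i-1}}{q_i},\quad k_i=[a_{i+1};a_{i+2},\dots]+\rho_i,\quad d_i=\Bigl|\xi-\frac{p_i}{q_i}\Bigr|,\quad \eta_i=\frac{d_i^2}{h^2}.
\]
Recall that for $x>0$
\begin{equation}\label{intermediate}
\frac{p_ix+p_{i-1}}{q_ix+q_{i-1}}-\frac{p_i}{q_i}=\frac{(-1)^i}{q_i^2(x+\rho_i)},
\end{equation}
and that the first fraction equals $\xi$ when $x+\rho_i=k_i$. Hence $d_i=1/(q_i^2k_i)$, and
\begin{equation}\label{sizes}
k_i\asymp q_i^{1/3}\geq h^{1/3},\qquad d_i\asymp k_i^{-7},\qquad \eta_{i+1}\asymp k_i^{-14/3}\eta_i,\qquad \eta_1\asymp h^{-20/3}.
\end{equation}
For $0\leq j\leq2\nu$ put $\xi_j=\xi+h+j$ and $\omega_j=h^2/(\xi_j^2+\xi_j)$. Since $h\geq5(2\nu+1)$, we have $\frac12\leq\omega_j\leq1$.

\smallskip

\noindent\emph{Step 2. One step near the target.} Fix $i\geq1$ and drop it from $k_i$, $\rho_i$, $d_i$ and $\eta_i$. Let $0\leq j<2\nu$ and let $l\in(k/4,k/2]$ be an integer. Let $I=[z,z']$ be the Farey interval with endpoints
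\[
h+j+\frac{p_i}{q_i}\qquad\text{and}\qquad h+j+\frac{p_il+p_{i-1}}{q_il+q_{i-1}} .
\]
Put $\theta(l)=k/(l+\rho)-1$, which lies in $[\frac12,3]$. By~\eqref{intermediate}, $\xi_j$ lies in $I$, at distances $d$ and $\theta(l)d$ from the endpoints.

Suppose that $|y-\xi_j|\leq7s\eta$. Since $\eta\leq d^2$ and $d$ is small, $y$ is interior to $I$. Moreover
\[
(y-z)(z'-y)=d^2\theta(l)\,(1+O(d)),\qquad y+zz'=(\xi_j^2+\xi_j)(1+O(d)).
\]
Thus~\eqref{Psi} gives
\begin{equation}\label{move}
\Psi_I(y)-\xi_{j+1}=y-\xi_j+\eta\,\bigl(\omega_j\theta(l)+O(d)\bigr),
\end{equation}
and the last summand lies between $0$ and $4\eta$.

This step can also be taken backwards. If $y^+$ is rational and $|y^+-\xi_{j+1}|\leq6s\eta$, then by~\eqref{move} and the intermediate value theorem $y^+=\Psi_I(y)$ for some $y$ with $|y-\xi_j|\leq7s\eta$. This $y$ is rational, because $\Psi_I$ is fractional linear with rational coefficients.

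\smallskip

\noindent\emph{Step 3. The induction.} We construct the first chain forwards from $y_0$ and the second backwards from $y'_{2\nu}$, $s$ steps at a time. We do it so that, for $1\leq i\leq r+1$,
\begin{equation}\label{invariant}
\xi_{(i-1)s}-y_{(i-1)s}\ \text{ and }\ y'_{2\nu-(i-1)s}-\xi_{2\nu-(i-1)s}\ \text{ lie in } [1.2s\eta_i,\,1.3s\eta_i].
\end{equation}
By~\eqref{sizes} we have $0.1s\eta_1\geq h^{-7}$. So we can choose $y_0$ and $y'_{2\nu}$ in $h^{-7}\ZZ$ satisfying~\eqref{invariant} for $i=1$. They lie in $[1,2h]$.

Assume~\eqref{invariant} for some $i\leq r$, and let $u$ be either of the two differences appearing in it. The number $\tau=(u-1.25s\eta_{i+1})/\eta_i$ lies in $[1.1s,1.4s]$. Let $j$ run over the indices of the next $s$ steps of the corresponding chain, a step having index $j$ if it goes from position $j$ to position $j+1$. Lemma~\ref{dense} gives integers $l_j\in(k_i/4,k_i/2]$ with
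\[
\Bigl|\sum_j\omega_j\theta(l_j)-\tau\Bigr|\leq k_i^{-4.7}.
\]
Take the $s$ steps of Step 2 with these values of $l$, forwards for the first chain and backwards for the second. Each of them changes the deviation from the target by at most $4\eta_i$. So the deviation never exceeds $5.3s\eta_i$, and Step 2 applies every time. In both cases, \eqref{move} and~\eqref{sizes} show that the new difference is
\[
u-\eta_i\bigl(\tau+O(k_i^{-4.7})\bigr)=1.25s\,\eta_{i+1}+O\bigl(k_i^{-1/30}\eta_{i+1}\bigr).
\]
For $h$ large this proves~\eqref{invariant} for $i+1$.

Finally, \eqref{invariant} for $i=r+1$ gives $y_\nu<\xi_\nu<y'_\nu$ and
\[
y'_\nu-y_\nu\leq2.6s\,\eta_{r+1}\leq q_{r+1}^{-1}\leq h^{-(4/3)^r}.\qedhere
\]
\end{proof}

\section{The exponent in Matsusaka's theorem}\label{conclusion}

We now put together the results of Sections~\ref{products} and~\ref{chains}.

\begin{proof}[Proof of Theorem~\ref{main}]
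Let $\nu=240r$, so that $n\geq2\nu+1$. Take the chains of Proposition~\ref{meet} and put $A=(h^7y_0)(h^7y'_{2\nu})$. This is an integer with $2\leq A\leq4h^{16}$, and $A/y_0$ and $A/y'_{2\nu}$ are integers. Let $X$, $H$, $L$ and $\Gamma$ be given by Proposition~\ref{variety}. Then $K_X$ is ample. Since $h\geq64$ and $h\geq n$,
\[
(16A)^nn!\leq(64nh^{16})^n\leq h^{18n},
\]
which proves 1).

If $|mL|$ is base--point--free, then Lemma~\ref{norm} and Proposition~\ref{variety} give
\[
1\leq m^n\,A\,(y'_\nu-y_\nu)\,(L^{n-1}\cdot H)\leq m^n\,h^{18n-(4/3)^r}.
\]
This proves 2).

If $mL-K_X$ is nef, then so is $mL-H$. Hence $H\cdot\Gamma\leq mA\,(y'_\nu-y_\nu)\,H\cdot\Gamma$, and $m\geq h^{(4/3)^r-17}$. This proves 3).
\end{proof}

\begin{cor}\label{exponent}
For every $n>480$,
\[
e(n)\geq\frac{(4/3)^{\lfloor(n-1)/480\rfloor}}{18n^2}-\frac1n .
\]
In particular $e(n)\geq2^{n/1200}$ for all large $n$, and $\log e(n)\asymp n$ as $n\to\infty$. The same lower bounds hold if, in the definition of $e(n)$, we only consider varieties with ample canonical bundle and only ask that $|mL|$ be base--point--free, or that $mL-K_X$ be nef.
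\end{cor}

\begin{proof}
Suppose that the property in question holds with exponent $e$ and constant $C$. Applying it to the pairs in Theorem~\ref{main}, we get
\[
C\,(2h^{18n})^e+1\geq h^{(4/3)^r/n-18}
\]
for all large $h$. Letting $h\to\infty$ gives the first inequality. The second follows because $(4/3)^{1/480}>2^{1/1200}$. The upper bound for $\log e(n)$ is given by~\cite{Siu02}.
\end{proof}

\begin{remark}
Knowing the whole Hilbert polynomial, as in Matsusaka's original statement, does not help. The variety $X$ is a double cover of a complete intersection in $\prod S_j\times(\PP^1)^{n-2\nu-1}$, and the classes of the equations and of the branch divisor depend only on $n$. By~\eqref{Lzero} and Riemann--Roch, $\chi(mL)$ is then a polynomial of degree $n$ in $mA$, $mA/y_0$ and $mA/y'_{2\nu}$, with coefficients depending only on $n$. Thus every coefficient of the Hilbert polynomial of $L$ is $O(h^{16n})$, the implied constant depending on $n$. So a bound for $m$ that is polynomial in all these coefficients must also have degree exponential in $n$.
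\end{remark}

\begin{remark}
We have not tried to optimize the numerical constants, and our lower bound says nothing in small dimension. Corollary~\ref{exponent} and Siu's theorem place the limit points of $e(n)^{1/n}$ in the interval $[2^{1/1200},2]$. We do not know whether this sequence converges, nor whether the value $2$ is attained.
\end{remark}

\end{document}
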